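\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ab}{\mathbf{Ab}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\supp}{supp}

\title{Sharpening Kadison-Singer Type Results\\ for Matrices and Hyperbolic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kyng, Luh and Song strengthened the Kadison-Singer theorem by showing that rank-one matrices can be signed with discrepancy at most four standard deviations. Zhang and Zhang proved the same bound for rank-one vectors in a hyperbolicity cone. For rank-one matrices in isotropic position, Song and Yue recently placed the best constant between $2$ and $2.176$.

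We prove three results, none of which restricts the rank:
\begin{itemize}
\item For positive semidefinite matrices, two deviations suffice. This is optimal, and it shows that the best constant in Weaver's form of the Kadison-Singer problem is exactly $2$.
\item For every hyperbolic polynomial, $\sqrt6$ deviations suffice.
\item For every hyperbolic polynomial, vectors of small trace can be signed within $2+o(1)$ deviations, which is asymptotically optimal.
\end{itemize}
The main new tool is an inequality of Hodge-Riemann type for a mixed adjugate matrix.
\end{abstract}

\section{Introduction}

Weaver \cite{w04} recast the Kadison-Singer problem \cite{ks59} as a question about discrepancy, and Marcus, Spielman and Srivastava answered it in that form.

\begin{theorem}[\cite{mss15}]\label{thm:mss}
If $u_1,\dots,u_n\in\CC^d$ satisfy $\sum_iu_iu_i^*=I$ and $\|u_i\|^2\le\epsilon$, then $\|\sum_is_iu_iu_i^*\|\le\sqrt{8\epsilon}+2\epsilon$ for some $s\in\{\pm1\}^n$.
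\end{theorem}

Let $c_*$ be the least constant for which this bound can be replaced by $c_*\sqrt\epsilon$. Bownik, Casazza, Marcus and Speegle \cite{bcms19} obtained the bound $\sqrt{8\epsilon(1-2\epsilon)}$ for $\epsilon\le1/4$. Song and Yue \cite{sy26} have announced that $2\le c_*\le2.176$ (we quote their result from \cite{v26}).

Kyng, Luh and Song \cite{kls20} dropped the isotropy assumption and bounded the discrepancy by $4\|\sum_i(u_iu_i^*)^2\|^{1/2}$. Xie, Xu and Zhu \cite{xxz22} lowered the $4$ to $3$. In another direction, Br\"and\'en \cite{b18} proved Theorem~\ref{thm:mss} with an arbitrary hyperbolic polynomial in place of the determinant. Zhang and Zhang combined the two directions. In the notation of Section~\ref{sec:results}, their theorem reads as follows.

\begin{theorem}[{\cite[Theorems 1.5 and B.1]{zz23}}]\label{thm:zz}
If $v_1,\dots,v_n\in\Gamma_+$ have hyperbolic rank at most one, then there are $s_i\in\supp(\xi_i)$ with $\|\sum_i(s_i-\mu_i)v_i\|_h\le4\sigma$.
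\end{theorem}

These results leave open the following question:
\begin{center}
\emph{How many deviations are really needed, and does the rank matter?}
\end{center}

\subsection{Our results}\label{sec:results}

Let $h\in\R[x_1,\dots,x_m]$ be homogeneous of degree $d\ge1$, with $h(e)>0$. It is \emph{hyperbolic} in direction $e$ if $t\mapsto h(te-v)$ is real-rooted for each $v\in\R^m$. The roots are the \emph{eigenvalues} of $v$. Their sum $\tr_h[v]$ is linear in $v$, their largest modulus $\|v\|_h$ is a seminorm, and the number of nonzero ones is the rank of $v$. The vectors with nonnegative (positive) eigenvalues form the convex cone $\Gamma_+$ (respectively $\Gamma_{++}$). We write $u\preceq v$ if $v-u\in\Gamma_+$. For the determinant on Hermitian matrices and $e=I$, all these notions have their usual meaning.

Throughout, $\xi_1,\dots,\xi_n$ are independent, finitely supported real random variables with means $\mu_i$ and variances $\tau_i^2$. For $v_1,\dots,v_n\in\Gamma_+$ we put
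\[
\sigma^2:=\Big\|\sum_{i=1}^n\tau_i^2\tr_h[v_i]\,v_i\Big\|_h .
\]

\begin{theorem}[Main Result I]\label{thm:det}
Let $A_1,\dots,A_n$ be positive semidefinite Hermitian matrices of any rank. There are $s_i\in\supp(\xi_i)$ such that
\[
\Big\|\sum_{i=1}^n(s_i-\mu_i)A_i\Big\|\le2\,\Big\|\sum_{i=1}^n\tau_i^2\tr[A_i]\,A_i\Big\|^{1/2}.
\]
\end{theorem}

The constant is optimal already for signs and rank-one matrices in isotropic position (see \cite{sy26} and Appendix~\ref{sec:example}). This determines $c_*$.

\begin{corollary}\label{cor:weaver}
Theorem~\ref{thm:mss} holds with the bound $2\sqrt\epsilon$, and $c_*=2$.
\end{corollary}

Not every hyperbolic polynomial has a determinantal representation, even after taking powers \cite{b11}, so the general case needs separate arguments. Our second result removes the rank hypothesis from Theorem~\ref{thm:zz} and lowers its constant.

\begin{theorem}[Main Result II]\label{thm:hyp}
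Let $h$ be hyperbolic and let $v_1,\dots,v_n\in\Gamma_+$ have any rank. There are $s_i\in\supp(\xi_i)$ such that $\|\sum_i(s_i-\mu_i)v_i\|_h\le\sqrt6\,\sigma$.
\end{theorem}

Our third result gives the optimal constant for all hyperbolic polynomials when the vectors are small, which is the regime of the Kadison-Singer problem.

\begin{theorem}[Main Result III]\label{thm:small}
For every $\gamma>0$ there is $\epsilon>0$, depending only on $\gamma$, with the following property. Let $h$ be hyperbolic, and let $v_1,\dots,v_n\in\Gamma_+$ satisfy $\sum_i\tr_h[v_i]v_i\preceq e$ and $\tr_h[v_i]\le\epsilon$. Then $\|\sum_is_iv_i\|_h\le2+\gamma$ for some $s\in\{\pm1\}^n$.
\end{theorem}

By scaling, if $\sum_iv_i\preceq e$ and $\tr_h[v_i]\le\epsilon$, then some signing has norm at most $(2+o(1))\sqrt\epsilon$ as $\epsilon\to0$. The leading term in \cite{b18} is $\sqrt{8\epsilon}$.

We do not obtain the bound $2\sigma$ for general $h$ and vectors of arbitrary size. There we show only that the best constant lies in $[2,\sqrt6]$. All three theorems are existence results.

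\section{Related work}

\paragraph*{Interlacing Polynomials} The papers \cite{mss15,kls20,b18,zz23} reduce discrepancy to the largest root of a mixed characteristic polynomial, and then apply the barrier method. In rank one our polynomial is the one in \cite{kls20,zz23}. The paper \cite{zz23} also treats strongly Rayleigh distributions, which we do not consider. Matrix-valued companions of mixed determinantal polynomials appear in the work of Lin and Zhou \cite{lz26} on graph signings.

\paragraph*{Potential Methods} Ezeunala and Jiang \cite{ej26} found a polynomial-time algorithm for the rank-one matrix problem; see also Kathuria \cite{k26}. Akbas and Sra \cite{as26} and Jadbabaie, Saberi and Sra \cite{jss26} extended it to all ranks at the scale $\|\sum_i\tr[A_i]A_i\|^{1/2}$, the latter with constant $3.37$. Our proof of Theorem~\ref{thm:small} adapts the potential of \cite{ej26}, together with its alternative between endpoint moves and second-order moves.

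\paragraph*{Free Probability and Hodge Theory} The value $2\sigma$ is the classical bound for the free semicircular model, whose resolvent solves the matrix Dyson equation \cite{l99,bbvh23}. Lemma~\ref{lem:dyson} is a one-sided version of that equation, and it plays the role of the vertex recursion of Heilmann and Lieb \cite{hl72}. The signature argument behind it is inspired by Timorin's mixed Hodge-Riemann relations \cite{t98} and by Lorentzian polynomials \cite{bh20}.

\section{Proof Overview}

\subsection{Bounds from the Mixed Characteristic Polynomial}

\paragraph*{Defining the polynomial.} Two copies of $h$ control the two ends of the spectrum. Write $D_a$ for the derivative in direction $a$, put $a_i=(v_i,0)$ and $b_i=(0,v_i)$, and define
\begin{equation}\label{eq:Z}
Z_t(X,Y):=\exp\Big(-t\sum_{i=1}^n\tau_i^2D_{a_i}D_{b_i}\Big)\,h(X)h(Y).
\end{equation}
Let $\varrho$ be the largest root of $x\mapsto Z_1(xe,xe)$. We show that some assignment has discrepancy at most $\varrho$. Using the full exponential is what allows arbitrary rank.

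\paragraph*{Bounding the root for determinants.} Let $G$ be the $X$-gradient of $\log Z_1$ at $(xI,xI)$, where $x>\varrho$. We prove that
\begin{equation}\label{eq:dyson}
G^{-1}\succeq xI-\sum_i\tau_i^2\tr[GA_i]A_i .
\end{equation}
Hence $x\le\|G\|^{-1}+\sigma^2\|G\|$, and choosing $x$ with $\|G\|=1/\sigma$ gives $\varrho<2\sigma$. The difference between the two sides of \eqref{eq:dyson} is a value of a certain Hermitian form. We control the signature of this form while applying the differential operator one rank-one factor at a time.

\paragraph*{Bounding the root in general.} For general $h$ we run a barrier argument in continuous time. Its loss is governed by the correlation between the directions $a_i$ and $b_i$. This correlation vanishes at $t=0$, and bounding its growth gives the constant $\sqrt6$.

\subsection{Vectors of Small Trace}

We minimize a potential over fractional signings. It keeps a reserve for each fractional coordinate, which grows slightly faster than linearly in the barrier function. This forces the barrier functions of these coordinates to be small, so that they almost decouple. A random direction then has negative curvature, unless every coordinate is already close to $\pm1$.

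\paragraph*{Roadmap.} Appendix~\ref{sec:prelim} collects preliminaries, and Appendix~\ref{sec:round} reduces discrepancy to $\varrho$. Appendices~\ref{sec:det}, \ref{sec:hyp} and~\ref{sec:small} prove the three main results in order. Appendix~\ref{sec:example} gives the matching lower bound.

\appendix

\section{Preliminaries}\label{sec:prelim}

\paragraph{Conventions.} A vector of $\Gamma_+$ with zero trace has seminorm zero. We therefore discard all indices with $\tr_h[v_i]=0$ or $\tau_i=0$. We may assume that some index remains, so that $\sigma>0$. We often use the identity $D_vh(xe)/h(xe)=\tr_h[v]/x$.

\subsection{Stable polynomials}

\begin{definition}
Let $K$ be an open convex cone in a finite-dimensional real space $E$, and fix $\e\in K$. A real polynomial $P$ on $E$ is \emph{$K$-stable} if it has no zero in $E+\mathrm{i}K$ and its top-degree part is positive on $K$. The set of points \emph{above its roots} is
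\[
\Ab_P:=\{p\in E: P(p+s\e)>0\text{ for all }s\ge0\}.
\]
\end{definition}

For example, $h$ is $\Gamma_{++}$-stable and $\Ab_h=\Gamma_{++}$. As usual, a real polynomial is \emph{real stable} if it does not vanish when all variables lie in the open upper half-plane.

\begin{fact}\label{fac:stable}
Let $P$ be $K$-stable, $a,b\in\overline K$ and $c\ge0$.
\begin{enumerate}
\item[(i)] $\Ab_P$ is a convex connected component of $\{P\ne0\}$, and $\Ab_P+\overline K\subseteq\Ab_P$. The restriction of $P$ to any line meeting $\Ab_P$ is real-rooted.
\item[(ii)] Either $D_aP\equiv0$, or $D_aP$ is $K$-stable and $\Ab_P\subseteq\Ab_{D_aP}$.
\item[(iii)] $P':=\exp(-cD_aD_b)P$ is $K$-stable, and $\Ab_{P'}\subseteq\Ab_P$.
\end{enumerate}
\end{fact}

\begin{proof}
The homogenization of $P$ is hyperbolic in every direction of $K\times\{0\}$, and $\Ab_P$ is the slice of its open cone at height one. So (i) and (ii) are G{\aa}rding's theorems \cite{g59}; see also \cite[Theorem 3.1]{b18}.

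For (iii), recall that $1-c\partial_{z_1}\partial_{z_2}$ preserves real stability \cite{bb09}. Apply it to $P(x+sy+z_1a+z_2b)$ with $x\in E$ and $y\in K$, and set $z=0$. As the top-degree part is unchanged, this shows that $(1-cD_aD_b)P$ is $K$-stable. By (ii), this polynomial is nonpositive at the largest root of $s\mapsto P(p+s\e)$. Hence the operator does not decrease that root. Iterate $1-\frac ckD_aD_b$ a total of $k$ times, let $k\to\infty$, and use Hurwitz's theorem.
\end{proof}

The Helton-Vinnikov theorem \cite{hv07,lpr05} states that if $f\in\R[y,z]$ has $f(0)=1$ and is real-rooted on each line through $0$, then $f=\det(I+yA+zB)$ with $A,B$ real symmetric. With Fact~\ref{fac:stable}(i) it gives the following.

\begin{fact}\label{fac:hv}
If $P$ is $K$-stable, $p\in\Ab_P$ and $a,b\in\overline K$, then there are real symmetric $A,B\succeq0$ with $P(p+ya+zb)=P(p)\det(I+yA+zB)$.
\end{fact}

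\subsection{Barrier functions}

On $\Ab_P$ define $\Phi_a:=D_a\log P$ and $Q_{a,b}:=-D_aD_b\log P$.

\begin{lemma}\label{lem:barrier}
Let $P$ be $K$-stable and $a,b,w\in\overline K$. At every $p\in\Ab_P$:
\begin{enumerate}
\item[(a)] $\Phi_a\ge0$, $\ 0\le Q_{a,b}\le\Phi_a\Phi_b$, and $0\le D_a^2\Phi_b\le2\Phi_aQ_{a,b}$.
\item[(b)] $Q_{a,b}\le\Phi_a\cdot\big(\Phi_b-\lim_{s\to\infty}\Phi_b(p+sa)\big)$.
\item[(c)] $|D_aD_b\Phi_w|\le\sqrt{Q_{a,b}}\,(Q_{a,w}+Q_{b,w})$.
\item[(d)] If $D_wP\not\equiv0$, then $Q_{\e,w}>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the representation of Fact~\ref{fac:hv} we have $\Phi_a=\tr A$, $\Phi_b=\tr B$, $Q_{a,b}=\tr[AB]$ and $D_a^2\Phi_b=2\tr[A^2B]$. This gives (a). If $\Pi$ projects onto the range of $A$, then the limit in (b) is $\tr[B(I-\Pi)]$, and (b) follows from $A\preceq\tr[A]\,\Pi$. For (d), the function $s\mapsto\Phi_w(p+s\e)$ is positive, convex and tends to $0$, so its derivative is negative.

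For (c) it suffices to prove $(D_aD_b\Phi_w)^2\le4Q_{a,b}Q_{a,w}Q_{b,w}$. By Hurwitz's theorem, $g(y,z,s):=P(p+ya+zb+sw)$ is real stable. Suppose first that $g$ is multi-affine. Then $g_yg_z-gg_{yz}\ge0$ on $\R^3$ \cite{b07}. Moreover $g(y,z,s)=g(y,z,0)\,(1+s\Phi_w(p+ya+zb))$. So at $(0,0,s)$ this inequality becomes
\[
Q_{a,b}-r\,D_aD_b\Phi_w+r^2Q_{a,w}Q_{b,w}\ge0,\qquad r=\frac s{1+s\Phi_w}.
\]
Since $r$ takes all real values but at most one, the discriminant is nonpositive, as required.

In general, $g$ is the diagonal restriction of its polarization. This is a multi-affine polynomial, symmetric in each of three groups of $k$ variables, and it is real stable \cite{bb09}. Apply the multi-affine case to one variable from each group. By symmetry, both sides of the desired inequality are then divided by $k^6$.
\end{proof}

In particular, $\Phi_b$ does not increase along directions of $\overline K$. For $P=h$ and $w\in\Gamma_+$ with $D_wh\not\equiv0$, the function $1/\Phi_w$ is concave on $\Gamma_{++}$ \cite[Theorem 3.1]{b18}, so $\Phi_w$ is convex there.

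\section{From Discrepancy to the Mixed Characteristic Polynomial}\label{sec:round}

The following lemma takes the place of an interlacing family.

\begin{lemma}\label{lem:round}
Let $P$ be $K$-stable and $a,b\in\overline K$. Let $\xi$ be finitely supported, with mean $0$ and variance $\tau^2$. If $p$ is above the roots of $\exp(-\tau^2D_aD_b)P$, then $p+s(a-b)\in\Ab_P$ for some $s\in\supp(\xi)$.
\end{lemma}

\begin{proof}
By Fact~\ref{fac:stable}(iii), $p$ is above the roots of $\exp(-cD_aD_b)P$ for all $c\in[0,\tau^2]$. In particular $p\in\Ab_P$, so we may assume $0\notin\supp(\xi)$. Let $-\beta<0<\alpha$ be the support points nearest to $0$ on either side. Then $\E[(\xi-\alpha)(\xi+\beta)]\ge0$, that is, $\alpha\beta\le\tau^2$.

Suppose that both $s=\alpha$ and $s=-\beta$ fail. Take $k\times k$ matrices $A,B$ from Fact~\ref{fac:hv}. Then $\det(I+s(A-B))$ has roots in $(0,\alpha]$ and in $[-\beta,0)$. After an orthogonal change of basis, $A-B$ is therefore diagonal, with first entry at most $-1/\alpha$ and second entry at least $1/\beta$.

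The polynomial $F:=\exp(-\tau^2D_AD_B)\det$ on real symmetric $k\times k$ matrices $X$ is stable for the positive definite cone. By homogeneity, for $x\ge1$,
\[
F(xI)=\frac{x^k}{P(p)}\,\big(\exp(-\tau^2x^{-2}D_aD_b)P\big)(p)>0 .
\]
Hence $I\in\Ab_F$. Differentiate $F$ once in each of $X_{33},\dots,X_{kk}$, and let primes denote leading $2\times2$ blocks. The result is $\det X'-\tau^2\nu$, where
\[
\nu=D_{A'}D_{B'}\det=\det A'+\det B'-\det(A'-B')\ge\frac1{\alpha\beta}\ge\frac1{\tau^2}.
\]
It is thus nonpositive at $I$, which contradicts Fact~\ref{fac:stable}(ii).
\end{proof}

Now take $K=\Gamma_{++}\times\Gamma_{++}$ and $\e=(e,e)$. The polynomials $Z_t$ in \eqref{eq:Z} are $K$-stable for $t\ge0$, and $\Ab_{Z_0}=K$.

\begin{corollary}\label{cor:round}
There are $s_i\in\supp(\xi_i)$ with $\|\sum_i(s_i-\mu_i)v_i\|_h\le\varrho$.
\end{corollary}

\begin{proof}
For $x>\varrho$ we have $x\e\in\Ab_{Z_1}$. Apply Lemma~\ref{lem:round} once for each $i$. This yields $S=\sum_i(s_i-\mu_i)v_i$ with $(xe+S,xe-S)\in K$, that is, $\|S\|_h<x$. There are finitely many assignments, so we can let $x\downarrow\varrho$.
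\end{proof}

\section{Two Deviations for Matrices}\label{sec:det}

This section proves Theorem~\ref{thm:det}. We define the mixed adjugate, prove a signature inequality for it, and deduce \eqref{eq:dyson}.

\subsection{Defining the mixed adjugate}

A \emph{system} is a list of $r$ pairs $(f_j,g_j)\in\CC^{d_1}\times\CC^{d_2}$. Let $X,Y$ be Hermitian matrix variables of sizes $d_1,d_2$. Let $K$ be the cone of positive definite pairs, and $\e=(I,I)$. Define
\[
L:=\exp\Big(-\sum_{j=1}^rD_{(f_jf_j^*,0)}D_{(0,g_jg_j^*)}\Big),\qquad Z:=L[\det X\det Y],\qquad M:=L[\adj(X)\det Y].
\]
The polynomial $Z$ is $K$-stable, with top-degree part $\det X\det Y$. We record three properties.
\begin{enumerate}
\item[(P1)] $Z$ and $M$ are affine along every direction $(ff^*,0)$ or $(0,gg^*)$. This holds for minors, and $L$ commutes with derivatives.
\item[(P2)] $u^*Mu=D_{(uu^*,0)}Z$, so $M$ is the $X$-gradient of $Z$. For $u\ne0$ this polynomial has nonzero top-degree part. Hence $M\succ0$ on $\Ab_Z$, by Fact~\ref{fac:stable}(ii).
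\item[(P3)] Let $a=(ff^*,0)$ with $f\ne0$, and let $U:\CC^{d_1-1}\to f^\perp$ be an isometry. If $\widehat Z,\widehat M$ belong to the system $(U^*f_j,g_j)_{j\le r}$, then
\[
D_aZ=\|f\|^2\,\widehat Z(U^*XU,Y),\qquad D_aM=\|f\|^2\,U\widehat M(U^*XU,Y)U^*.
\]
For $r=0$ this is seen by taking $f$ to be a coordinate vector. Applying $L$ gives the general case.
\end{enumerate}

Let $\mathcal D$ be the real span of $1$ and the directional derivatives in $(X,Y)$. Put $\mathcal F:=\mathcal D\otimes_\R\CC^{d_1}$, and identify $u\in\CC^{d_1}$ with $1\otimes u$. A polynomial $N$ with values in the Hermitian $d_1\times d_1$ matrices and a point $p$ define a Hermitian form on $\mathcal F$:
\[
\cB[N,p](D\otimes u,\,D'\otimes u'):=u^*\,(DD'N)(p)\,u' .
\]
We call $O\in\mathcal F$ \emph{primitive} for a form $\cB$ if $\cB(u,O)=0$ for all $u\in\CC^{d_1}$.

\subsection{An inequality of Hodge-Riemann type}

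\begin{lemma}\label{lem:hr}
For every system and every $p\in\Ab_Z$, the form $\cB[M,p]$ is nonpositive on its primitive vectors.
\end{lemma}

\begin{proof}
We use induction on $r$, for all sizes $d_1,d_2$ at once. There is nothing to prove if $d_1=0$.

\paragraph*{Base case.} Let $r=0$. Then $p=(X,Y)$ with $X,Y\succ0$, and $M=ZX^{-1}$. Write $O=u_0+\sum_{k\ge1}D_{(S_k,T_k)}\otimes u_k$, and let subscripts on $M$ denote the corresponding derivatives. Primitivity means $Mu_0=-\sum_kM_ku_k$, so
\[
\cB[M,p](O,O)=\sum_{k,l\ge1}u_k^*\big(M_{kl}-M_kM^{-1}M_l\big)u_l .
\]
Put $\tilde S_k=X^{-1/2}S_kX^{-1/2}$, $\tilde T_k=Y^{-1/2}T_kY^{-1/2}$ and $\tilde u_k=X^{-1/2}u_k$. Differentiating $ZX^{-1}$ turns the right-hand side into
\[
Z\sum_{k,l}\Big(\tilde u_k^*\tilde S_l\tilde S_k\tilde u_l-\tr[\tilde S_k\tilde S_l]\,\tilde u_k^*\tilde u_l-\tr[\tilde T_k\tilde T_l]\,\tilde u_k^*\tilde u_l\Big).
\]
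With $\theta_{\alpha\beta\gamma}:=\sum_l(\tilde S_l)_{\alpha\beta}(\tilde u_l)_\gamma$, the sum equals
\[
\sum_{\alpha,\beta,\gamma}\theta_{\alpha\beta\gamma}\overline{\theta_{\gamma\beta\alpha}}-\sum_{\alpha,\beta,\gamma}|\theta_{\alpha\beta\gamma}|^2-\Big\|\sum_l\tilde T_l\otimes\tilde u_l\Big\|_F^2 .
\]
This is nonpositive by the Cauchy-Schwarz inequality.

\paragraph*{Inductive step.} Let $Z,M$ come from $r$ pairs, and add a pair $(f,g)$. We may assume $f,g\ne0$. Put $a=(ff^*,0)$ and $b=(0,gg^*)$. By (P1), the new system has
\[
Z'=(1-D_aD_b)Z,\qquad M'=(1-D_aD_b)M.
\]
Let $p\in\Ab_{Z'}$. By Fact~\ref{fac:stable}, $p$ is above the roots of $Z$, $D_aZ$ and $D_aD_bZ$. Since $Z(p)>D_aD_bZ(p)$, we can choose $y,z>0$ with
\[
yz=1,\qquad y<\frac{Z(p)}{D_aZ(p)},\qquad z<\frac{D_aZ(p)}{D_aD_bZ(p)} .
\]
By (P1) and Fact~\ref{fac:stable}(i), we have $p-ya\in\Ab_Z$ and $p-zb\in\Ab_{D_aZ}$.

Let $\cB,\cB_a,\cB_{ab},\cB'$ be the forms of $M$, $D_aM$, $D_aD_bM$ and $M'$ at $p$. Then
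\begin{equation}\label{eq:split}
\cB'=(\cB-y\cB_a)+y\,(\cB_a-z\cB_{ab}).
\end{equation}
By (P1), the two forms in parentheses are $\cB[M,p-ya]$ and $\cB[D_aM,p-zb]$. Each is nonpositive on its own primitive vectors. For the first, this is the induction hypothesis. For the second, it is the induction hypothesis for the system in (P3), pulled back by $u\mapsto U^*u$ and $D_{(S,T)}\mapsto D_{(U^*SU,T)}$.

For $u\in\CC^{d_1}$, the definitions and (P1) give
\begin{equation}\label{eq:shift}
\begin{aligned}
\cB(D_a\otimes u,\cdot)&=\cB_a(u,\cdot),&\qquad\cB_a(D_a\otimes u,\cdot)&=0,\\
\cB_a(D_b\otimes u,\cdot)&=\cB_{ab}(u,\cdot),&\cB_{ab}(D_b\otimes u,\cdot)&=0 .
\end{aligned}
\end{equation}
By (P3), $\cB_a(f,\cdot)=\cB_{ab}(f,\cdot)=0$. For $u\notin\CC f$, the polynomials $D_{(uu^*,0)}D_aZ$ and $D_{(uu^*,0)}D_aD_bZ$ are nonzero, and hence positive at $p$. So on $\CC^{d_1}$ both $\cB_a$ and $\cB_{ab}$ are positive semidefinite with kernel $\CC f$. Consequently each of them represents every conjugate-linear functional on $\CC^{d_1}$ that vanishes at $f$.

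Consider the subspace
\[
\mathcal S:=\{O\in\mathcal F:\ O\text{ is primitive for }\cB_a,\ \ \cB(f,O)=0\}.
\]
Its codimension is at most $(d_1-1)+1=d_1$. We show that both terms of \eqref{eq:split} are nonpositive at every $O\in\mathcal S$.

\emph{First term.} Since $\cB(f,O)=0$, there is $u_0$ with $\cB_a(u,u_0)=\cB(u,O)$ for all $u$. By \eqref{eq:shift}, the vector $O':=O-D_a\otimes u_0$ is primitive for both $\cB$ and $\cB_a$. Also, in both forms, $D_a\otimes u_0$ is orthogonal to itself and to $O$. Therefore
\[
(\cB-y\cB_a)(O,O)=(\cB-y\cB_a)(O',O')\le0 .
\]

\emph{Second term.} Choose $u_1$ and then $u_2$ such that, for all $u$,
\[
\cB_{ab}(u,u_1)=\cB_{ab}(u,O),\qquad\cB_{ab}(u,u_2)=\cB_a(u,u_1).
\]
Put $R:=u_1-D_b\otimes u_2$. By \eqref{eq:shift}, $O-R$ is primitive for both $\cB_a$ and $\cB_{ab}$, and hence orthogonal to $R$ in both forms. Moreover,
\[
\cB_a(R,R)=-\cB_a(u_1,u_1)\le0,\qquad\cB_{ab}(R,R)=\cB_{ab}(u_1,u_1)\ge0 .
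\]
Therefore $(\cB_a-z\cB_{ab})(O,O)\le(\cB_a-z\cB_{ab})(O-R,O-R)\le0$.

We have shown that $\cB'\le0$ on $\mathcal S$. By (P2), $\cB'$ is positive definite on $\CC^{d_1}$. If a $\cB'$-primitive vector $O$ had $\cB'(O,O)>0$, then $\cB'$ would be positive definite on $\CC^{d_1}\oplus\CC O$. This space has dimension $d_1+1$, so it meets $\mathcal S$ nontrivially, a contradiction.
\end{proof}

\subsection{From the signature to a Dyson inequality}

\begin{lemma}\label{lem:dyson}
Let $p=(X_0,Y_0)\in\Ab_Z$ and $G:=M(p)/Z(p)$. Write $\partial_j:=D_{(0,g_jg_j^*)}$. Then
\[
G^{-1}\succeq X_0-\sum_j\frac{\partial_jZ(p)}{Z(p)}\,f_jf_j^* .
\]
\end{lemma}

\begin{proof}
If $\ell$ is a linear function of $X$ and $N$ is any polynomial, the Leibniz rule gives
\begin{equation}\label{eq:comm}
L[\ell N]=\Big(\ell-\sum_j\ell(f_jf_j^*)\,\partial_j\Big)L[N].
\end{equation}
The $\partial_j$ act on $Y$ only, so they commute with multiplication by functions of $X$. Fix $w\in\CC^{d_1}$, and put $\cB:=\cB[M,p]$ and $O:=X_0w-\sum_j\partial_j\otimes f_jf_j^*w$. Apply \eqref{eq:comm} to the entries of $Xw$ and $w^*X$, and use $\adj(X)X=\det(X)I$. We get
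\begin{align*}
\cB(u,O)&=L[u^*\adj(X)Xw\,\det Y](p)=Z(p)\,u^*w,\\
\cB(O,O)&=L[w^*X\adj(X)Xw\,\det Y](p)=L[w^*Xw\,\det X\det Y](p)\\
&=w^*\Big(Z(p)X_0-\sum_j\partial_jZ(p)\,f_jf_j^*\Big)w .
\end{align*}
The first line shows that $O-G^{-1}w$ is primitive. Lemma~\ref{lem:hr} now gives
\[
0\ge\cB(O-G^{-1}w,\,O-G^{-1}w)=\cB(O,O)-Z(p)\,w^*G^{-1}w .\qedhere
\]
\end{proof}

\subsection{Putting it together: proof of Theorem~\ref{thm:det}}

Write $\tau_iA_i=\sum_kf_{ik}f_{ik}^*$. Then $Z_1$ is the polynomial $Z$ of the system formed by all pairs $(f_{ik},f_{il})$. For $x>\varrho$, let $G(x):=M/Z$ at $(xI,xI)$. Since $Z_1$ is symmetric in $X$ and $Y$, the matrix $G(x)$ is also the $Y$-gradient of $\log Z_1$ there. So Lemma~\ref{lem:dyson} is exactly \eqref{eq:dyson}. As $G(x)\succ0$ and $\tr[GA_i]\le\|G\|\tr[A_i]$, we obtain
\[
\|G(x)\|^{-1}\ge x-\sigma^2\|G(x)\|\qquad\text{for all }x>\varrho .
\]
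Now $2\tr G(x)=\frac{\mathrm d}{\mathrm dx}\log Z_1(xI,xI)$ tends to $\infty$ as $x\downarrow\varrho$, and to $0$ as $x\to\infty$. By continuity, $\|G(x)\|=1/\sigma$ for some $x>\varrho$. For this $x$ we get $\varrho<x\le2\sigma$, and Corollary~\ref{cor:round} completes the proof. \qed

\section{\texorpdfstring{$\sqrt6$}{Sqrt 6} Deviations for Hyperbolic Polynomials}\label{sec:hyp}

\subsection{A continuous barrier argument}

For $x\ge1$ define
\[
t(x):=\int_1^x\frac{\mathrm du}{1+\sqrt{1-1/u}}=\int_1^x\big(u-\sqrt{u^2-u}\big)\,\mathrm du .
\]

\begin{lemma}\label{lem:flow}
If $\sigma<1$, then $x\e\in\Ab_{Z_{t(x)}}$ for all $x\ge1$.
\end{lemma}

\begin{proof}
Here $\Phi$ and $Q$ refer to $Z_{t(x)}$, and are evaluated at $x\e$ unless stated otherwise. Call $x$ \emph{good} if $x\e\in\Ab_{Z_{t(x)}}$, $\Phi_\e\le2d$, and $\Phi_{a_i},\Phi_{b_i}\le\tr_h[v_i]$ for all $i$.

The value $x=1$ is good. If $x$ is good, then $\Phi_\e\le2d$ shows that all roots of $s\mapsto Z_{t(x)}(s\e)$ are at most $x-1/(2d)$. So the good set is closed. It remains to show that at a good $x$, each $\Phi_w$ with $w\in\{\e,a_1,b_1,\dots,a_n,b_n\}$ has negative total derivative in $x$.

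As $R\to\infty$ we have $Z_t(X+Re,Y)=h(e)h(Y)R^d+O(R^{d-1})$. By monotonicity, for all $s\ge0$,
\[
\Phi_{b_i}(x\e+sa_i)\ge\lim_{R\to\infty}\Phi_{b_i}\big(x\e+sa_i+(Re,0)\big)=\frac{\tr_h[v_i]}x .
\]
Lemma~\ref{lem:barrier}(b) therefore gives $Q_{a_i,b_i}\le\tr_h[v_i]^2(1-1/x)$.

From \eqref{eq:Z} we have $\partial_t\log Z_t=-\sum_i\tau_i^2(\Phi_{a_i}\Phi_{b_i}+D_{a_i}\Phi_{b_i})$. Apply $D_w$, and then Lemma~\ref{lem:barrier}(c):
\begin{align*}
\partial_t\Phi_w&=\sum_i\tau_i^2\big(\Phi_{b_i}Q_{a_i,w}+\Phi_{a_i}Q_{b_i,w}-D_{a_i}D_{b_i}\Phi_w\big)\\
&\le\big(1+\sqrt{1-1/x}\big)\sum_i\tau_i^2\tr_h[v_i]\,Q_{a_i+b_i,w}\ \le\ \frac{\sigma^2}{t'(x)}\,Q_{\e,w}.
\end{align*}
The last step uses $\sigma^2\e-\sum_i\tau_i^2\tr_h[v_i](a_i+b_i)\in\overline K$ and Lemma~\ref{lem:barrier}(a). By Lemma~\ref{lem:barrier}(d), the total derivative is
\[
t'(x)\,\partial_t\Phi_w-Q_{\e,w}\le-(1-\sigma^2)Q_{\e,w}<0 .\qedhere
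\]
\end{proof}

\subsection{Putting it together: proof of Theorem~\ref{thm:hyp}}

Direct integration gives $t(9/5)=\frac{17}{50}+\frac{\ln5}8>\frac{27}{50}$. By homogeneity, $Z_t(x\e)=t^dZ_1(x\e/\sqrt t)$. So whenever $\sigma<1$, Lemma~\ref{lem:flow} gives
\[
\varrho<\frac{9/5}{\sqrt{27/50}}=\sqrt6 .
\]
Both $\varrho$ and $\sigma$ scale linearly with the vectors, so $\varrho\le\sqrt6\,\sigma$ in general. Apply Corollary~\ref{cor:round}. \qed

\section{Asymptotically Two Deviations for Hyperbolic Polynomials}\label{sec:small}

Theorem~\ref{thm:small} will follow from the next lemma.

\begin{lemma}\label{lem:frac}
Let $\delta\in(0,1)$ and $c:=(1+2\delta)^3$, and let $\epsilon$ be small enough in terms of $\delta$. Under the hypotheses of Theorem~\ref{thm:small}, there is $x\in[-1,1]^n$ with $1-x_i^2\le\delta$ for all $i$ and $\|\sum_ix_iv_i\|_h\le1+2^\delta c+\delta$.
\end{lemma}

In this section $\Phi$ and $Q$ refer to $P=h$. The notation $o(\cdot)$ refers to $\epsilon\to0$ with $\delta$ fixed, uniformly in all other data.

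\subsection{Defining the potential}

Let $\psi(x):=1-x^2$ if $1-x^2>\delta$, and $\psi(x):=0$ otherwise. This function is lower semicontinuous. Let $\phi(q):=cq(1+q/\epsilon)^\delta$ for $q\ge0$. It is increasing and convex, and
\begin{equation}\label{eq:phi}
q\phi'(q)\le2\phi(q),\qquad q\phi''(q)\le2\delta\,\phi'(q).
\end{equation}
A \emph{state} consists of $t\in\R$, $x\in[-1,1]^n$ and $y^+,y^-\in\R^n$ such that $X^\pm:=te-\sum_iy_i^\pm v_i\in\Gamma_{++}$ and
\begin{equation}\label{eq:state}
y_i^\pm\ge\pm x_i+\psi(x_i)\,\phi(q_i^\pm)\quad\text{for all }i,\qquad\text{where }q_i^\pm:=\Phi_{v_i}(X^\pm)>0 .
\end{equation}
Its \emph{cost} is $t+\frac\delta{2d}\big(\Phi_e(X^+)+\Phi_e(X^-)\big)$. Since $te\mp\sum_ix_iv_i\succeq X^\pm$, every state satisfies $\|\sum_ix_iv_i\|_h<t\le\text{cost}$.

Take $x=0$, $y_i^\pm=2^\delta c\tr_h[v_i]$ and $t=1+2^\delta c$. Then $X^\pm\succeq e$, so $q_i^\pm\le\tr_h[v_i]\le\epsilon$ and $\Phi_e(X^\pm)\le d$. This is a state of cost at most $1+2^\delta c+\delta$.

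The sublevel sets of the cost are compact. Indeed, $t$ is bounded, $y_i^\pm\ge-1$, and $\tr_h[X^\pm]>0$ bounds $y^\pm$ from above. Also, $\Phi_e$ is the sum of the reciprocal eigenvalues, so $X^\pm$ stays away from the boundary of the cone. Finally, \eqref{eq:state} is a closed condition by semicontinuity.

Fix a state of minimum cost, and let $J:=\{i:\psi(x_i)>0\}$. Lemma~\ref{lem:frac} follows once we show that $J=\emptyset$. Suppose that $k:=|J|\ge1$.

\subsection{First-order conditions}

At any minimizer, all constraints \eqref{eq:state} are tight. Otherwise we could lower one $y_i^\pm$ slightly. By Lemma~\ref{lem:barrier}(a) and (d), this raises no $q_j^\pm$ and strictly lowers the cost.

Next, $y_i^\pm<1$ for $i\in J$. Otherwise, replacing $x_i$ by $\pm1$ would give a minimizer in which the constraint on $y_i^\mp$ is slack.

From now on all indices lie in $J$, and we omit the superscript $\pm$. Write $\psi_i=\psi(x_i)$, $\phi_i=\phi(q_i)$ and $Q_{ij}=Q_{v_i,v_j}(X)$. We have shown $\psi_i\phi_i<2$. Hence
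\begin{equation}\label{eq:qsmall}
\phi_i<2/\delta,\qquad q_i\le\kappa:=(2\epsilon^\delta/\delta)^{1/(1+\delta)}=o(1).
\end{equation}
Put $T_{ij}:=\psi_i\phi'(q_i)Q_{ij}$, the derivative of $\psi_i\phi(q_i)$ in $y_j$. By Lemma~\ref{lem:barrier}(a) and \eqref{eq:phi},
\begin{equation}\label{eq:T}
0\le T_{ij}\le2\psi_i\phi_iq_j\le4q_j .
\end{equation}

Vary only $t$ and the $y_j^\pm$ with $j\in J$. By Lemma~\ref{lem:barrier}(d), increasing $t$ makes all constraints indexed by $J$ slack to first order. So the Karush-Kuhn-Tucker conditions hold: for each sign there are multipliers $\lambda_i\ge0$ with
\begin{equation}\label{eq:kkt}
\lambda_j=\frac\delta{2d}\,Q_{e,v_j}(X)+\sum_i\lambda_iT_{ij}.
\end{equation}
Thus $\lambda_j>\sum_i\lambda_iT_{ij}\ge0$, and the nonnegative matrix $T$ has spectral radius less than one.

\subsection{Second-order conditions}

Keep $t$ fixed and move $x$ along a line, in a direction $\dot x\in\R^J$. Since $I-T$ is invertible, the implicit function theorem gives a smooth curve of states with tight constraints. Its velocity satisfies
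\[
\dot y_i=\beta_i\dot x_i+(T\dot y)_i,\qquad\beta_i:=\pm1-2x_i\phi_i .
\]
Along this curve the cost equals the Lagrangian, whose $y$-gradient vanishes at the minimizer by \eqref{eq:kkt}. The second derivative of the cost is nonnegative, which means that
\begin{equation}\label{eq:second}
\sum_\pm\sum_i\lambda_i\phi_i\dot x_i^2\le\sum_\pm\Big(\dot y^\top H\dot y-2\sum_{i,j}\frac{\lambda_ix_i}{\psi_i}T_{ij}\dot x_i\dot y_j\Big).
\end{equation}
Here $H$ is half the Hessian in $y$ of $\frac\delta{2d}\Phi_e(X)+\sum_i\lambda_i\psi_i\phi(q_i)$. This function is convex, so $H\succeq0$. By Lemma~\ref{lem:barrier}(a), \eqref{eq:phi} and \eqref{eq:kkt},
\[
H_{jj}\le\frac\delta{2d}\,q_jQ_{e,v_j}+\sum_i\lambda_i\psi_i\Big(\phi'(q_i)+\frac12\phi''(q_i)q_i\Big)q_jQ_{ij}\le(1+\delta)\lambda_jq_j .
\]

\paragraph*{Rescaling.} Put $\omega_i:=\lambda_i^+\phi_i^++\lambda_i^-\phi_i^-$, $z_i:=\sqrt{\omega_i}\,\dot x_i$ and $u_j:=\sqrt{\lambda_jq_j}\,\dot y_j$. For each sign, $u$ is a linear function of $z$, and the equations above become
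\begin{equation}\label{eq:scaled}
u=\Theta z+Nu,\qquad\|z\|^2\le\sum_\pm\big(u^\top Cu+z^\top Ru\big),
\end{equation}
where $\Theta$ is diagonal and
\[
\Theta_{ii}=\beta_i\sqrt{\frac{\lambda_iq_i}{\omega_i}},\quad N_{ij}=\sqrt{\frac{\lambda_iq_i}{\lambda_jq_j}}\,T_{ij},\quad C_{ij}=\frac{H_{ij}}{\sqrt{\lambda_iq_i\lambda_jq_j}},\quad R_{ij}=\frac{-2x_i\lambda_iT_{ij}}{\psi_i\sqrt{\omega_i\lambda_jq_j}} .
\]
We have $C\succeq0$ and $C_{jj}\le1+\delta$. To bound Frobenius norms, apply \eqref{eq:T} to one factor $T_{ij}$, and then sum over $i$ using \eqref{eq:kkt}. Together with \eqref{eq:qsmall} and $\omega_i\ge\lambda_i\phi_i$, this gives
\begin{equation}\label{eq:norms}
\|N\|_F^2\le4\kappa k,\qquad\|R\|_F^2\le8k/\delta,\qquad|R_{ii}|\le4\sqrt{\phi_iq_i}=o(1).
\end{equation}

We also claim that $\beta_i^2q_i\le\phi_i/(1+2\delta)$. If $\phi_i\le\delta$, this follows from $|\beta_i|\le1+2\delta$ and $q_i\le\phi_i/c$. If $\phi_i>\delta$, it follows for small $\epsilon$ from $\beta_i^2q_i\le(1+4/\delta)^2\kappa$. Consequently
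\begin{equation}\label{eq:main}
\|\Theta\|\le1,\qquad\sum_\pm\tr[\Theta C\Theta]\le\frac{1+\delta}{1+2\delta}\,k .
\end{equation}

\paragraph*{Choosing a random direction.} Let $\eta:=\kappa^{1/4}$, which we may assume is at most $1/2$. Let $\mathcal S$ be the space of those $z\in\R^J$ for which, for both signs,
\begin{itemize}
\item $u$ is orthogonal to the right singular vectors of $N$ with singular value above $\eta$, and
\item $Nu$ is orthogonal to the eigenvectors of $C$ with eigenvalue above $1/\eta$.
\end{itemize}
By \eqref{eq:norms} and $\tr C\le2k$, the codimension of $\mathcal S$ is at most $2(4\eta^2+2\eta)k\le8\eta k$. On $\mathcal S$ we have $\|Nu\|\le\eta\|u\|$ and hence $\|u\|\le2\|z\|$. It follows that
\begin{equation}\label{eq:err}
\|Nu\|\le2\eta\|z\|,\qquad\|C^{1/2}Nu\|\le2\sqrt\eta\,\|z\| .
\end{equation}

Let $z$ be a standard Gaussian vector of $\mathcal S$, and let $\Pi$ be the orthogonal projection onto $\mathcal S$. Then $\E\|z\|^2\ge(1-8\eta)k$. By \eqref{eq:norms}, \eqref{eq:main} and \eqref{eq:err}, for each sign,
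\begin{align*}
\E[u^\top Cu]&\le\big(\sqrt{\tr[\Theta C\Theta]}+2\sqrt{\eta k}\big)^2=\tr[\Theta C\Theta]+o(k),\\
\E[z^\top R\Theta z]&=\tr[R\Theta]-\tr[R\Theta(I-\Pi)]\le k\max_i|R_{ii}|+\|R\|_F\sqrt{8\eta k}=o(k),\\
\E[z^\top RNu]&\le\|R\|_F\cdot2\eta\sqrt k=o(k).
\end{align*}
The last line holds because the map $z\mapsto Nu$ on $\mathcal S$ has Frobenius norm at most $2\eta\sqrt k$. Take expectations in \eqref{eq:scaled} and divide by $k$. We get $1\le\frac{1+\delta}{1+2\delta}+o(1)$, which is false for small $\epsilon$. Hence $J=\emptyset$, and Lemma~\ref{lem:frac} is proved. \qed

\subsection{Putting it together: proof of Theorem~\ref{thm:small}}

Take $x$ from Lemma~\ref{lem:frac}, and let $\xi_i\in\{\pm1\}$ have mean $x_i$. Its variance is at most $\delta$. So Theorem~\ref{thm:hyp} gives signs with $\|\sum_i(s_i-x_i)v_i\|_h\le\sqrt{6\delta}$, and
\[
\Big\|\sum_is_iv_i\Big\|_h\le1+2^\delta(1+2\delta)^3+\delta+\sqrt{6\delta}.
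\]
This is at most $2+\gamma$ when $\delta$ is small. \qed

\section{Examples and Discussions}\label{sec:example}

\paragraph*{Two deviations are necessary.} The bound $c_*\ge2$ is due to Song and Yue \cite{sy26}. We include a short construction so that the paper is self-contained.

Take the complete $k\Delta$-ary tree of depth $\ell$, with one coordinate for each vertex. Split the children of each inner vertex $v$ into $\Delta$ groups of size $k$. For each such group $W$, take the vector $\mathbf 1_v+\mathbf 1_W$. For each leaf $v$, take $\Delta$ copies of $\mathbf 1_v$. Call all these vectors $w_i$.

The adjacency matrix $A$ of the tree has norm $2\sqrt{k\Delta}\cos\frac\pi{\ell+2}$, and
\[
F:=\sum_iw_iw_i^\top=\Delta I+A+\sum_W\mathbf 1_W\mathbf 1_W^\top .
\]
So for fixed $k$ and $\Delta\to\infty$, all eigenvalues of $F$ are $(1+o(1))\Delta$. The vectors $u_i:=F^{-1/2}w_i$ are isotropic, and $\|u_i\|^2\le\epsilon$ with $\epsilon=(1+o(1))(k+1)/\Delta$.

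Let $S=\sum_is_iw_iw_i^\top$ for arbitrary signs, and let $\Lambda$ be the diagonal matrix with entries $(-1)^{\text{depth}}$. Then $(S-\Lambda S\Lambda)/2$ is a signed adjacency matrix of the tree, so it has the same spectrum as $A$. Hence $\|S\|\ge\|A\|$, and
\[
\Big\|\sum_is_iu_iu_i^\top\Big\|\ge\frac{\|A\|}{\|F\|}=(2-o(1))\sqrt{\frac k{k+1}}\,\cos\frac\pi{\ell+2}\cdot\sqrt\epsilon .
\]
Here $\sigma^2\le\epsilon\to0$. Taking $k$ and $\ell$ large shows that the constant $2$ cannot be lowered in Theorem~\ref{thm:det} or in Theorem~\ref{thm:small}. It also proves $c_*\ge2$. Theorem~\ref{thm:det} gives $c_*\le2$, so Corollary~\ref{cor:weaver} follows.

\paragraph*{The remaining case.} Lemma~\ref{lem:dyson} rests on the identity $\adj(X)X=\det(X)I$, for which we have no hyperbolic substitute. By Corollary~\ref{cor:round}, the inequality $\varrho\le2\sigma$ for all hyperbolic polynomials would replace $\sqrt6$ by $2$ in Theorem~\ref{thm:hyp}. We leave this question open.

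\end{document}
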